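\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\red}{/\!/}

\begin{document}

\title{Rings of invariants with a given Hilbert series}
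\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that only finitely many graded algebras with a given Hilbert series occur as the ring of invariants $\CC[V]^G$ of a complex reductive group, where neither the group $G$ nor the representation $V$ is fixed. It is enough to prescribe the order of the pole of the Hilbert series at $t=1$ and a positive lower bound for its leading coefficient $1/N$. For a finite group acting faithfully, $N$ is the group order. We show that for every reductive group the ring of invariants is generated in degrees at most $N^2$, whatever the dimensions of $G$, $V$ and $V\red G$.
\end{abstract}

\maketitle

\section*{Introduction}

The Hilbert series is usually the first thing one knows about the ring of invariants $R=\CC[V]^G$ of a complex reductive group, since the Molien--Weyl formula computes it without producing a single invariant. It says little about $G$ and $V$. For instance, the series
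$$\frac{1}{(1-t^2)^3}$$
belongs to the action of the orthogonal group $O_n$ on $\CC^n\oplus\CC^n$ for every $n\geq 2$. It does not determine $R$ either. In the examples just given $R$ is a polynomial ring, but Stanley \cite{Sta79} observed that the same series belongs to the singular ring $\CC[x^2,xy,y^2,z^4]$ of invariants of an abelian group of order $8$. So one is led to ask whether the Hilbert series determines $R$ up to finitely many possibilities.

For finite groups the answer is classical. Write
$$H_R(t)=\frac{1}{N}\cdot\frac{1}{(1-t)^{d}}+\ldots$$
for the Laurent expansion of the Hilbert series at $t=1$. If $G\subset GL(V)$ is finite, then Molien's formula gives $d=\dim V$ and $N=|G|$, which leaves finitely many conjugacy classes of groups. Moreover, by Noether's theorem \cite{Noe16} the ring $R$ is generated in degrees at most $N$.

For infinite groups, several finiteness theorems are known in which a group is fixed in advance. Popov \cite{Pop92} proved that a connected semisimple group has only finitely many representations without fixed vectors whose ring of invariants has a given homological dimension. Alexeev and Brion \cite{AB05} showed that finitely many affine $G$--varieties have a given multiplicity-free $G$--module as their coordinate ring, and An, Yu and Yu \cite{AYY13} obtained the corresponding statement for homogeneous spaces of a compact group, with arbitrary multiplicities. The general bounds of Popov \cite{Pop81} and Derksen \cite{Der01} for the degrees of generators are likewise expressed through data of the action. Derksen shows that $R$ is generated in degrees at most $\max\{2,\frac38 d\sigma^2\}$ if the null cone is defined by invariants of degrees at most $\sigma$, and he bounds $\sigma$ by the degrees of the orbits. As the example of $O_n$ shows, these results cannot be applied directly when only the Hilbert series is given.

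In this article we answer the question affirmatively, for all reductive groups and all representations at once. Just as for finite groups, the first term of the Laurent expansion suffices:
\begin{quote}
\emph{For all $d$ and $N_0$, the rings of invariants $\CC[V]^G$ of dimension $d$ with $N\leq N_0$ fall into finitely many isomorphism classes of graded algebras.}
\end{quote}
This is Theorem \ref{main}. It holds more generally for graded direct summands of polynomial rings. If $G$ is connected and $V$ is a cyclic module, for example an irreducible one, then $d$ need not be prescribed. Along the way we obtain a version of Noether's theorem (Theorem \ref{noether}):
\begin{quote}
\emph{Every ring of invariants $\CC[V]^G$ is generated in degrees at most $N^2$.}
\end{quote}
More precisely, the bound is $N\cdot N^\circ$, where $N^\circ\leq N$ is the number attached to the identity component of $G$. For finite groups this is Noether's bound. We do not know whether the factor $N^\circ$ can be omitted in general.

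The proof of the finiteness theorem consists of a boundedness statement and a rigidity statement. This is also the pattern of Namikawa's finiteness theorem for conical symplectic singularities \cite{Nam16}, although both steps are proved by other means here.

We proceed as follows. In Section \ref{secsplit} we introduce split algebras, that is, graded direct summands $R$ of a polynomial ring $\CC[V]$, and we call $N$ the order of $R$. We show that the order bounds the degree of the general fibre of $V\to\Spec R$.

In Section \ref{secdeg} we turn this into degree bounds. Adapting Derksen's argument, we prove that the null cone is defined in degrees at most $N$. Then we pass from the null cone to generators with a loss which is linear in $d$. For rings of invariants, Weyl's polarization theorem and the inequality between degree and codimension allow us to eliminate $d$.

In Section \ref{secfin} we use the small subalgebras of Ananyan and Hochster \cite{AH20} to embed all split algebras of given dimension and bounded order in one polynomial ring, where they are parametrized by subsets of finitely many affine spaces. We show that a family in which split algebras are dense is generically isotrivial, and we deduce the finiteness theorem. Section \ref{secout} collects some questions which remain open.

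\section{Split algebras and their order}\label{secsplit}

Most of our arguments use the group only through its Reynolds operator, and in Section \ref{secfin} we will have to replace the ambient polynomial ring by one on which the group no longer acts. We therefore work with direct summands from the start. After fixing the terminology in Subsection \ref{defs}, we give the order a geometric meaning in Subsection \ref{fibre}.

\subsection{Definitions}\label{defs}

The ground field is $\CC$. Reductive groups may be disconnected, and representations are rational and finite dimensional. The polynomial ring $\CC[V]$ carries its standard grading, and isomorphisms of graded algebras preserve degrees.

\begin{definition}
A graded subalgebra $R\subset\CC[V]$ is \textit{split in} $\CC[V]$ if there is an $R$--linear map $\rho\colon\CC[V]\to R$ with $\rho(1)=1$. A graded algebra is \textit{split} if it is isomorphic to such a subalgebra for some $V$.
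\end{definition}

Replacing $\rho$ by its homogeneous component of degree $0$, we always assume that it preserves degrees. The main examples are the rings $\CC[V]^G$ with $G$ reductive, where $\rho$ is the Reynolds operator.

Let $R$ be split in $\CC[V]$. Every ideal $I\subset R$ satisfies $I\,\CC[V]\cap R=I$. Hence $R$ is noetherian, so finitely generated, and the morphism
$$\pi\colon V\longrightarrow Y:=\Spec R$$
is surjective. By Boutot's theorem \cite{Bou87}, $Y$ has rational singularities. In particular, $R$ is normal and Cohen--Macaulay.

\begin{remark}\label{weights}
Allowing weights gives nothing new. Let $P=\CC[x_1,\ldots,x_n]$ be graded by positive integers $\deg x_i=w_i$. The substitution $x_i\mapsto y_i^{w_i}$ embeds $P$ in the standard graded ring $\CC[y_1,\ldots,y_s]$ for any $s\geq n$, and the latter is a free $P$--module with a basis of monomials containing $1$. Thus every graded subalgebra of $P$ which is a direct summand of $P$ is split in $\CC[y_1,\ldots,y_s]$.
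\end{remark}

\begin{definition}
Let $R=\bigoplus_{m\geq0}R_m$ be a finitely generated graded domain of dimension $d$ with $R_0=\CC$, and let $H_R(t)=\sum_m\dim R_m\,t^m$. The \textit{order} of $R$ is the positive rational number $N(R)$ given by
$$\frac{1}{N(R)}=\lim_{t\to1}\,(1-t)^dH_R(t).$$
We denote by $\beta(R)$ the least integer $b\geq0$ such that $R$ is generated by $R_{\leq b}:=\bigoplus_{m\leq b}R_m$.
\end{definition}

The poles of $H_R(t)/(1-t)$ are roots of unity, and only the pole at $1$ has order greater than $d$. Therefore
\begin{equation}\label{growth}
\dim R_{\leq m}=\frac{1}{N(R)}\cdot\frac{m^d}{d!}+O(m^{d-1}).
\end{equation}

\begin{remark}\label{rank}
Let $R\subset R'$ be a finite extension of graded domains as above, of rank $r$. Then $R'$ contains a graded free $R$--module of rank $r$ with quotient of dimension less than $d$, so that $N(R)=r\cdot N(R')$. In particular $N(\CC[V]^G)=|G|$ for a finite subgroup $G\subset GL(V)$. In general the order is not an integer. For $\CC^*$ acting on $\CC^6$ with weights $(1,1,1,-1,-1,-1)$, the Hilbert series is $(1+4t^2+t^4)/(1-t^2)^5$ and the order is $16/3$.
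\end{remark}

\subsection{The degree of the general fibre}\label{fibre}

The only split algebra of dimension $0$ is $\CC$, with $N=1$ and $\beta=0$. From here to the end of Subsection \ref{generators} we fix an algebra $R$ of dimension $d\geq1$ which is split in $\CC[V]$, and we put $n:=\dim V$.

By the degree of an equidimensional closed subset of an affine space we mean the degree of its projective closure. By generic smoothness and generic flatness, there is a smooth dense open subset $Y^\circ\subset Y$ over which $\pi$ is smooth and over which all fibres have the same degree. We call this degree $\delta$. It is a positive integer, which a priori depends on the embedding of $R$.

\begin{prop}\label{deltaN}
We have $\delta\leq N(R)$, and $\dim R_{\leq m}\leq\binom{m+d}{d}$ for every $m\geq0$.
\end{prop}

\begin{proof}
Let $y\in Y^\circ$. The fibre $\pi^{-1}(y)$ is smooth of codimension $d$, so a general affine subspace $L\subset V$ of dimension $d$ meets it transversally in $\delta$ points. At these points $\pi|_L\colon L\to Y$ is \'etale. Hence $\pi|_L$ is dominant and generically finite, and its degree is at least $\delta$ because all fibres near $y$ contain at least $\delta$ points.

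Consequently, restriction to $L$ embeds $R_{\leq m}$ in the space $\CC[L]_{\leq m}$ of polynomials of degree at most $m$ on $L$. This gives the second assertion. Furthermore, there are $b_1,\ldots,b_\delta\in\CC[L]$ which are linearly independent over $R$. If $c$ is the maximum of their degrees, then $\bigoplus_i R_{\leq m}b_i\subset\CC[L]_{\leq m+c}$, so that
$$\delta\cdot\dim R_{\leq m}\leq\binom{m+c+d}{d}.$$
Letting $m$ tend to infinity and using \eqref{growth}, we obtain $\delta\leq N(R)$.
\end{proof}

\section{Degree bounds}\label{secdeg}

Since Hilbert, generators of rings of invariants have been bounded in two steps: one first looks for equations of the null cone and then controls the whole ring by means of these equations. We carry out the two steps for split algebras in Subsections \ref{nullcone} and \ref{generators}. The resulting bound depends on $d$ and $N(R)$, which is all that the finiteness theorem requires. In Subsection \ref{dimfree} we return to groups and remove the dependence on $d$.

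\subsection{Equations of the null cone}\label{nullcone}

For $t\geq1$ let $J_t\subset R$ be the ideal generated by $R_1,\ldots,R_t$. For large $t$ its zero set is the vertex $o:=\pi(0)$ of $Y$. We record the degrees at which its height grows.

\begin{definition}
For $1\leq j\leq d$ let $\sigma_j$ be the least $t$ such that $J_t$ has height at least $j$. We put $\sigma=\sigma(R):=\sigma_d$.
\end{definition}

Thus $\sigma_1\leq\ldots\leq\sigma_d$, and $\sigma$ is the least degree in which the null cone $\pi^{-1}(o)$ is defined as a set. For rings of invariants, Derksen \cite{Der01} bounds $\sigma$ by applying the Reynolds operator to a polynomial which vanishes on an orbit but not at the origin. We use the same idea. Since Proposition \ref{deltaN} only controls general fibres, we apply it to a family of general fibres and pass to the limit.

\begin{thm}\label{sigma}
We have $\sigma\leq\delta\leq N(R)$.
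\end{thm}

\begin{proof}
Let $y\in Y\setminus\{o\}$. We have to find a homogeneous element of $R$ of degree between $1$ and $\delta$ which does not vanish at $y$.

Choose a smooth irreducible curve $T$, a point $t_0\in T$ and a morphism $T\to Y$ sending $t_0$ to $y$ and $T\setminus\{t_0\}$ into $Y^\circ$. Let $\OO$ be the local ring of $T$ at $t_0$ and $K$ its field of fractions. Then $F:=V\times_Y\Spec K$ is a smooth closed subscheme of $\Aff^n_K$ of pure dimension $e:=n-d$ and of degree $\delta$. We regard $V$ as an affine chart of $\PP^n$ and denote by $\ZZ$ the closure of $F$ in $\PP^n_\OO$. Its special fibre $Z_0\subset\PP^n$ has dimension $e$. The affine part of $\ZZ$ lies in the closed subscheme $V\times_Y\Spec\OO$ of $\Aff^n_\OO$. Hence $Z_0\cap V\subset\pi^{-1}(y)$, and in particular $0\notin Z_0$.

The union of the lines joining $0$ to the points of $Z_0$ is closed of dimension at most $e+1$. So it is disjoint from some linear subspace $\Lambda\subset\PP^n$ of dimension $n-e-2$, where $\Lambda$ is empty if $d=1$. The projection $q\colon\PP^n\setminus\Lambda\to\PP^{e+1}$ with centre $\Lambda$ then satisfies
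\begin{equation}\label{avoid}
q(0)\notin q(Z_0).
\end{equation}
The scheme $\ZZ\cap\Lambda_\OO$ is proper over $\OO$ with empty special fibre, so it is empty. Therefore $q$ induces a finite morphism $\ZZ\to\PP^{e+1}_\OO$. Its image is closed of pure codimension $1$, all components of the image dominate $\Spec\OO$, and the special fibre of the image is $q(Z_0)$. As $\OO[u_0,\ldots,u_{e+1}]$ is factorial, the image is the zero set of a squarefree form. The degree of this form is that of the hypersurface $q(\overline F)\subset\PP^{e+1}_K$, which is at most $\delta$. Pulling the form back by $q$ and dehomogenizing, we obtain
$$p\in\OO\otimes\CC[V]_{\leq\delta}$$
which vanishes on $F$. By \eqref{avoid}, its reduction $\bar p\in\CC[V]$ at $t_0$ satisfies $\bar p(0)\neq0$.

Let $I$ be the kernel of the map $K\otimes R\to K$ given by $T\to Y$. The ideal of $F$ in $K\otimes\CC[V]$ is generated by $I$, and it contains $p$ because $F$ is reduced. Since $\id\otimes\rho$ is $(K\otimes R)$--linear, we get $(\id\otimes\rho)(p)\in I$. In other words, the element $(\id\otimes\rho)(p)$ of $\OO\otimes R$ maps to zero in $\OO$. Reducing at $t_0$ we find
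$$\rho(\bar p)(y)=0.$$
Now $\rho(\bar p)=\bar p(0)+r_1+\ldots+r_\delta$ with $r_j\in R_j$, and $\bar p(0)\neq0$. Hence $r_j(y)\neq0$ for some $j$. This proves $\sigma\leq\delta$, and the other inequality is Proposition \ref{deltaN}.
\end{proof}

\subsection{From the null cone to generators}\label{generators}

Let $\omega$ be the graded canonical module of $R$. It is the module of regular $d$--forms on the smooth locus of $Y$, graded by the action of $\CC^*$. For rings of invariants the next lemma is due to Knop \cite{Kno89}.

\begin{lem}\label{omega}
We have $\omega_m=0$ for $m<d$.
\end{lem}

\begin{proof}
Let $\eta\in\omega_m$ be non-zero. As $Y$ has rational singularities, $\eta$ extends to a regular form on a resolution $\widetilde Y\to Y$. Choose a proper birational morphism $\widetilde V\to V$ with $\widetilde V$ smooth such that $\pi$ lifts to a morphism $\widetilde V\to\widetilde Y$. The rational form $\pi^*\eta$ is regular on $\widetilde V$, hence on $V$ outside a subset of codimension $2$, hence on $V$. It is non-zero because $\pi$ is dominant, and it is homogeneous of degree $m$. A non-zero homogeneous polynomial $d$--form has degree at least $d$.
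\end{proof}

If $R$ has a homogeneous system of parameters of degrees $e_1,\ldots,e_d$, the lemma shows that the quotient of $R$ by these parameters vanishes in degrees above $\sum_j(e_j-1)$; this is the classical argument of Kempf \cite{Kem79} and Knop. In general there are no such parameters of degrees $\sigma_1,\ldots,\sigma_d$. We get around this by forming generic linear combinations, as in the theory of generic linkage \cite{HU85}, and by assigning suitable degrees to their coefficients.

\begin{prop}\label{jumps}
We have $R_m\subset J_\sigma$ for every $m>\sum_{j=1}^d(\sigma_j-1)$. Consequently,
$$\beta(R)\leq\max\Big\{\sigma,\ \sum_{j=1}^d(\sigma_j-1)\Big\}\leq\max\{\sigma,\ d(\sigma-1)\}.$$
\end{prop}

\begin{proof}
For each $j$ choose finitely many homogeneous generators $f_{j\alpha}$ of $J_{\sigma_j}$ of degrees at most $\sigma_j$. Let $B$ be the polynomial ring in variables $t_{j\alpha}$, graded by $\deg t_{j\alpha}:=\sigma_j-\deg f_{j\alpha}\geq0$. Then
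$$g_j:=\sum_\alpha f_{j\alpha}\,t_{j\alpha}\in R\otimes B$$
is homogeneous of degree $\sigma_j$.

We claim that for $1\leq i\leq d$ the zero set of $g_1,\ldots,g_i$ has codimension at least $i$ in $Y\times\Spec B$. Let $Y_j\subset Y$ be the zero set of $J_{\sigma_j}$ and put $Y_0:=Y$. Then $Y_0\supset Y_1\supset\ldots\supset Y_d$ and $\codim Y_j\geq j$. The part of the zero set lying over $Y_i$ has codimension at least $i$. Over a point of $Y_l\setminus Y_{l+1}$ with $l<i$, the elements $g_{l+1},\ldots,g_i$ become non-zero linear forms in disjoint sets of variables. So the part lying over $Y_l\setminus Y_{l+1}$ has codimension at least $l+(i-l)=i$, and the claim follows.

Since $\omega\otimes B$ is a maximal Cohen--Macaulay module over $R\otimes B$, the claim shows that $g_1,\ldots,g_d$ is a regular sequence on it. Put $M:=(\omega\otimes B)/(g_1,\ldots,g_d)(\omega\otimes B)$ and $Q:=R/J_\sigma$. The $g_j$ annihilate $Q\otimes B$. Hence flat base change and the long exact sequences of the multiplications by $g_1,\ldots,g_d$ give graded isomorphisms
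\begin{align*}
\Ext^d_R(Q,\omega)\otimes B&\cong\Ext^d_{R\otimes B}(Q\otimes B,\omega\otimes B)\\
&\cong\Hom_{R\otimes B}(Q\otimes B,M)(\sigma_1+\ldots+\sigma_d).
\end{align*}
The last module is a submodule of $M(\sigma_1+\ldots+\sigma_d)$. By Lemma \ref{omega} and since $B$ has no elements of negative degree, it vanishes in degrees less than $d-\sum_j\sigma_j$.

On the other hand $Q$ has finite length, so graded local duality \cite[Section 3.6]{BH98} yields $\Ext^d_R(Q,\omega)\cong\Hom_\CC(Q,\CC)$. If $Q_m\neq0$, this module is non-zero in degree $-m$, whence $-m\geq d-\sum_j\sigma_j$. This is the first assertion. The second follows because a homogeneous element of $J_\sigma$ of degree greater than $\sigma$ is a sum of products of elements of smaller degree.
\end{proof}

\begin{remark}
The first bound for $\beta(R)$ is attained by the alternating group acting on $\CC^n$, $n\geq3$, where $\sigma_j=j$ and $\beta(R)=\binom n2$. A bound linear in $\sigma$ can also be extracted from the tight closure estimates of Smith \cite{Smi97} or from Derksen's estimates for syzygies \cite{Der04}. The point of the above proof is that it is short and takes all the $\sigma_j$ into account.
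\end{remark}

Together with Theorem \ref{sigma} and Proposition \ref{deltaN} we obtain:

\begin{cor}\label{bounded}
Let $R$ be a split algebra of dimension $d\geq1$, and let $D:=\lfloor d\cdot N(R)\rfloor$. Then $R$ is generated by at most $\binom{D+d}{d}$ homogeneous elements of degrees at most $D$.
\end{cor}

\subsection{A bound in terms of the order alone}\label{dimfree}

Now let $G$ be a connected reductive group and $V$ a representation with $V^G=0$. We assume that $R=\CC[V]^G$ is different from $\CC$, and we keep the notation $\pi$, $Y^\circ$ and $\delta$. Consider the isotypic decomposition of $V$ and the submodule obtained by truncating the multiplicities:
\begin{equation}\label{defU}
V=\bigoplus_\lambda V_\lambda\otimes\CC^{m_\lambda},\qquad U:=\bigoplus_\lambda V_\lambda\otimes\CC^{k_\lambda},\qquad k_\lambda:=\min\{m_\lambda,\dim V_\lambda\}.
\end{equation}
We denote by $\pr\colon V\to U$ the projection onto the first $k_\lambda$ copies of each $V_\lambda$. The first of the following two lemmas is Weyl's polarization theorem \cite{Wey39}. The second shows that $U$ has few invariants.

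\begin{lem}\label{weyl}
We have $\beta(\CC[V]^G)\leq\beta(\CC[U]^G)$.
\end{lem}

\begin{proof}
The group $L:=\prod_\lambda GL_{m_\lambda}$ acts on $V$ and commutes with $G$. By Cauchy's formula, only partitions with at most $k_\lambda$ rows occur in the $GL_{m_\lambda}$--module $\CC[V_\lambda\otimes\CC^{m_\lambda}]$. So for a suitable Borel subgroup of $L$, every highest weight vector in $\CC[V]$ lies in $\pr^*\CC[U]$. The subalgebra of $R$ generated in degrees at most $\beta(\CC[U]^G)$ is $L$--stable and contains $\pr^*\CC[U]^G$. Thus it contains all highest weight vectors of $R$ and is equal to $R$.
\end{proof}

\begin{lem}\label{dimU}
We have $\dim\CC[U]^G\leq\delta-1$.
\end{lem}

\begin{proof}
Choose $v\in V$ so general that $\pi(v)\in Y^\circ$, that every component of $u:=\pr(v)$ in \eqref{defU} is a tensor of rank $k_\lambda$, and that the fibre of $U\to U\red G$ through $u$ has codimension $\dim\CC[U]^G$. The rank condition means that $u$ generates the $G$--module $U$. The affine span of the orbit $Gu$ contains a fixed point, namely the average of $u$ over a maximal compact subgroup, and this point is $0$ because $U^G=0$. Hence the affine span of $Gu$ is $U$.

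Let $F$ be the connected component through $v$ of the smooth variety $\pi^{-1}(\pi(v))$. It is irreducible of degree at most $\delta$, and it contains $Gv$ since $G$ is connected. Let $X\subset U$ be the closure of $\pr(F)$. A linear map does not increase the degree \cite{Hei83}, so $\deg X\leq\delta$. As $X$ contains $Gu$, it lies in no affine hyperplane. An irreducible variety with this property satisfies $\deg X\geq\codim X+1$, see \cite{EH87}. Finally, the functions in $\pr^*\CC[U]^G\subset R$ are constant on $F$. So $X$ lies in the fibre of $U\to U\red G$ through $u$, and we conclude that
$$\dim\CC[U]^G\leq\codim X\leq\deg X-1\leq\delta-1.$$
\end{proof}

We can now treat arbitrary reductive groups.

\begin{thm}\label{noether}
Let $G$ be a reductive group with identity component $G^\circ$, and let $V$ be any representation of $G$. Put $R:=\CC[V]^G$ and $R^\circ:=\CC[V]^{G^\circ}$. Then
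$$\beta(R)\leq N(R)\cdot N(R^\circ)\leq N(R)^2.$$
\end{thm}

\begin{proof}
Suppose first that $G$ is connected. A trivial summand of $V$ contributes a free generator of degree $1$ and does not change the order, which is at least $1$ by Proposition \ref{deltaN}. So we may assume $V^G=0$ and $R\neq\CC$. Then $\CC[U]^G\neq\CC$ by Lemma \ref{weyl}. A point of $U$ outside the null cone of $U$ lies outside the null cone of $V$, and invariants on $V$ restrict to invariants on $U$. Hence Theorem \ref{sigma} gives $\sigma(\CC[U]^G)\leq\sigma(R)\leq\delta$. By Lemma \ref{weyl}, Proposition \ref{jumps} and Lemma \ref{dimU},
$$\beta(R)\leq\beta(\CC[U]^G)\leq\max\{\delta,(\delta-1)^2\}\leq N(R)^2.$$

In the general case let $\Gamma$ be the finite group of automorphisms of $R^\circ$ induced by $G$. Then $R=(R^\circ)^\Gamma$, and $N(R)=|\Gamma|\cdot N(R^\circ)$ by Remark \ref{rank}. Let $E$ be the sum of the components of $R^\circ$ of degrees $1,\ldots,\beta(R^\circ)$. The algebra $(\operatorname{Sym}E)^\Gamma$ surjects onto $R$, and by Noether's theorem it is generated by polynomials of degree at most $|\Gamma|$ in $E$. Therefore
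$$\beta(R)\leq|\Gamma|\cdot\beta(R^\circ)\leq|\Gamma|\cdot N(R^\circ)^2=N(R)\cdot N(R^\circ).$$
\end{proof}

\begin{remark}\label{equidim}
If $R$ is split in $\CC[V]$ and the null cone has codimension $d$, then Noether's own argument gives $\beta(R)\leq N(R)$. Indeed, choose a linear subspace $L\subset V$ of dimension $d$ meeting the null cone only in $0$. Then $\CC[L]$ is a finite extension of $R$, of rank $N(R)$ by Remark \ref{rank}. Since $R$ is normal, the characteristic polynomial of a linear form $\ell\in\CC[L]_1$ has its coefficients in $R$, and they are homogeneous of degrees at most $N(R)$. By Newton's identities the traces of the powers $\ell^m$ are polynomials in these coefficients. As $\ell$ varies, these traces span $R_m$.
\end{remark}

\section{The finiteness theorem}\label{secfin}

By Corollary \ref{bounded}, split algebras of given dimension and bounded order have a bounded number of generators of bounded degrees. Two difficulties remain: the generators are polynomials in an unbounded number of variables, and a bounded family of algebras may well contain infinitely many isomorphism classes. We deal with the first in Subsection \ref{small} and with the second in Subsection \ref{rigid}. The results are put together in Subsection \ref{conclusion}.

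\subsection{Bounding the number of variables}\label{small}

We use the following theorem of Ananyan and Hochster \cite{AH20}; see also \cite{ESS19}.

\begin{thm}[Ananyan--Hochster]\label{AH}
For all integers $r,D\geq1$ there is an integer $s(r,D)$ with the following property. Any $r$ forms of degrees at most $D$ in a polynomial ring over $\CC$, in any number of variables, lie in a subalgebra generated by a regular sequence of at most $s(r,D)$ forms of positive degree.
\end{thm}

\begin{prop}\label{onering}
Let $R$ be a split algebra generated by $r$ homogeneous elements of degrees at most $D$. Then $R$ is isomorphic to a subalgebra which is split in a standard graded polynomial ring in $s(r,D)$ variables.
\end{prop}

\begin{proof}
Let $R$ be split in $\CC[V]$. By Theorem \ref{AH} we have $R\subset P\subset\CC[V]$, where $P$ is generated by a regular sequence of at most $s(r,D)$ forms. These forms are algebraically independent, so $P$ is a positively graded polynomial ring. The restriction of $\rho$ to $P$ exhibits $R$ as a direct summand of $P$, and Remark \ref{weights} applies.
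\end{proof}

\subsection{Rigidity}\label{rigid}

We fix a standard graded polynomial ring $S$ and positive integers $e_1,\ldots,e_r$. For a point $z$ of the affine space
$$\Aff:=S_{e_1}\times\ldots\times S_{e_r}$$
let $R(z)\subset S$ be the subalgebra generated by the $r$ components of $z$.

It is well known that a differential operator on $S$ induces one on a direct summand by composition with the retraction; see for instance \cite{AHN17}. We apply this device to derivations in the direction of the parameters. We do not know that the retractions of the individual algebras fit together in a family, but only finitely many of their homogeneous components will be needed, and these are governed by a finite system of linear equations.

\begin{prop}\label{isotrivial}
Let $Z\subset\Aff$ be an irreducible closed subset. Suppose that the points $z\in Z$ for which $R(z)$ is split in $S$ are Zariski dense in $Z$. Then there is a dense open subset of $Z$ over which all the graded algebras $R(z)$ are isomorphic.
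\end{prop}

\begin{proof}
We will repeatedly replace $Z$ by a dense affine open subset, which does not affect the density hypothesis. So let $Z=\Spec A$ be smooth. Put $\SSS:=A\otimes S$, let $f_i\in\SSS_{e_i}$ be the tautological elements, and let $\RR:=A[f_1,\ldots,f_r]\subset\SSS$.

By generic freeness in the form of Hochster and Roberts \cite[Lemma 8.1]{HR74}, the quotient of a finitely generated $A$--algebra by a finitely generated $A$--subalgebra becomes a free $A$--module after inverting a non-zero element of $A$. So we may assume that $\SSS/\RR$ is free. Then each $\RR_j$ is a direct summand of the $A$--module $\SSS_j$, and the fibre of $\RR$ at a closed point $z\in Z$ is $R(z)$. Write
$$\RR=A[T_1,\ldots,T_r]/(F_1,\ldots,F_q),\qquad\deg T_i=e_i,$$
with homogeneous $F_l$. Fix an integer $m$ which is at least as large as all $e_i$ and all $\deg F_l$. We may assume that $\RR_0,\ldots,\RR_m$ are free $A$--modules.

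First we construct a truncated retraction. We look for $A$--linear maps $\rho_j\colon\SSS_j\to\RR_j$, $0\leq j\leq m$, such that
\begin{equation}\label{system}
\rho_0=\id,\qquad\rho_{j+e_i}(f_i\,p)=f_i\,\rho_j(p)\quad\text{for }p\in\SSS_j,\ j+e_i\leq m.
\end{equation}
In terms of bases this is a finite inhomogeneous system of linear equations over $A$. Its specialization at $z$ has a solution whenever $R(z)$ is split in $S$. On a dense open subset of $Z$, the matrix and the augmented matrix of the system both have their generic rank, and this subset contains such a point $z$. Hence the two generic ranks agree, and the system is solvable over the field of fractions of $A$. After shrinking $Z$ we have a solution $\rho=(\rho_j)$ over $A$. By \eqref{system} it satisfies $\rho(hp)=h\rho(p)$ for homogeneous $h\in\RR$ and $p\in\SSS$ with $\deg h+\deg p\leq m$. In particular $\rho(h)=h$ for $h\in\RR_{\leq m}$.

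Next we lift vector fields. Let $\partial$ be a $\CC$--derivation of $A$, and let it act on the coefficients of the polynomials in $\SSS$ and in $A[T_1,\ldots,T_r]$. Differentiating the identity $F_l(f)=0$ gives
$$(\partial F_l)(f)+\sum_{i=1}^r\frac{\partial F_l}{\partial T_i}(f)\cdot\partial f_i=0.$$
This is a homogeneous identity of degree at most $m$ in $\SSS$, so we can apply $\rho$ and obtain
$$(\partial F_l)(f)+\sum_{i=1}^r\frac{\partial F_l}{\partial T_i}(f)\cdot\rho(\partial f_i)=0$$
in $\RR$. Thus the derivation $A[T_1,\ldots,T_r]\to\RR$ which extends $\partial$ and sends $T_i$ to $\rho(\partial f_i)$ annihilates the ideal $(F_1,\ldots,F_q)$. It induces a derivation $\widetilde\partial$ of $\RR$ which extends $\partial$ and preserves degrees.

Finally we integrate. Let $c\colon\Delta\to Z$ be a holomorphic integral curve of $\partial$, defined on a disc. Since $(a\circ c)'=(\partial a)\circ c$ for all $a\in A$, the rule
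$$\nabla(\varphi\otimes h):=\varphi'\otimes h+\varphi\otimes\widetilde\partial h\qquad(\varphi\in\OO_\Delta,\ h\in\RR_j)$$
defines a holomorphic connection on each of the vector bundles $c^*\RR_j$. As $\widetilde\partial$ is a derivation, products of horizontal sections are horizontal. So parallel transport is an isomorphism of graded algebras $R(c(0))\cong R(c(t))$ for every $t\in\Delta$.

The variety $Z$ is smooth and affine, so its vector fields span every tangent space. By the inverse function theorem, the points reached from a given $z\in Z$ along successive integral curves fill a neighbourhood of $z$ in the classical topology. Hence the isomorphism class of $R(z)$ is locally constant on $Z$ in this topology. Being irreducible, $Z$ is connected, and the proposition follows.
\end{proof}

\begin{thm}\label{finitegen}
For all $r,D\geq1$ there are only finitely many isomorphism classes of split algebras generated by at most $r$ homogeneous elements of degrees at most $D$.
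\end{thm}

\begin{proof}
Allowing zero generators, we may assume that there are exactly $r$ generators, and we may fix their degrees $e_1,\ldots,e_r$. Let $S$ be the polynomial ring in $s(r,D)$ variables. By Proposition \ref{onering}, each of the algebras in question is isomorphic to some $R(z)$, $z\in\Aff$, which is split in $S$.

Suppose that there is an infinite subset $\Sigma\subset\Aff$ such that the algebras $R(z)$, $z\in\Sigma$, are split in $S$ and pairwise non-isomorphic. The closure of $\Sigma$ has an irreducible component $Z$ of positive dimension, and $\Sigma\cap Z$ is dense in $Z$. Every dense open subset of $Z$ therefore contains infinitely many points of $\Sigma$. This contradicts Proposition \ref{isotrivial}.
\end{proof}

\subsection{Split algebras of bounded order}\label{conclusion}

We arrive at our main result.

\begin{thm}\label{main}
For every integer $d\geq0$ and every real number $N_0$ there are only finitely many isomorphism classes of split algebras $R$ with $\dim R=d$ and $N(R)\leq N_0$.

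In particular, let $H(t)$ be a power series. As $G$ runs through all reductive groups and $V$ through all representations of $G$, the rings $\CC[V]^G$ with Hilbert series $H(t)$ fall into finitely many isomorphism classes of graded algebras.
\end{thm}

\begin{proof}
The case $d=0$ is trivial, and for $d\geq1$ the first assertion follows from Corollary \ref{bounded} and Theorem \ref{finitegen}. The second is a special case, because the Hilbert series determines the dimension and the order.
\end{proof}

Although orders need not be integers, they behave like integers in the following sense.

\begin{cor}
For fixed $d$, the orders of the split algebras of dimension $d$ form a subset of $[1,\infty)$ without accumulation points. In every dimension, a split algebra of order less than $2$ is a polynomial ring generated in degree $1$.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{main} and Proposition \ref{deltaN}. If $d\geq1$ and $N(R)<2$, then $\sigma=1$ by Theorem \ref{sigma}, so $R$ is generated by linear forms by Proposition \ref{jumps}.
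\end{proof}

The dimension cannot be left out of Theorem \ref{main}, since the invariants of $\{\pm1\}$ acting on $\CC^d$ have order $2$ for every $d\geq1$. For connected groups, the dimension can only be large compared to the order if some multiplicity in $V$ is large. Recall that a $G$--module is cyclic if and only if it contains each irreducible module $V_\lambda$ at most $\dim V_\lambda$ times.

\begin{cor}\label{cyclic}
Let $N_0$ be a real number. As $G$ runs through all connected reductive groups and $V$ through all cyclic $G$--modules, the rings $\CC[V]^G$ of order at most $N_0$ fall into finitely many isomorphism classes of graded algebras.
\end{cor}

\begin{proof}
Write $V=V^G\oplus V'$, so that $\dim V^G\leq1$ and the rings $\CC[V]^G$ and $\CC[V']^G$ have the same order. The module $V'$ coincides with its truncation \eqref{defU}. Either $\CC[V']^G=\CC$, or $\dim\CC[V']^G\leq N_0-1$ by Lemma \ref{dimU} and Proposition \ref{deltaN}. So the dimension of $\CC[V]^G$ is bounded, and Theorem \ref{main} applies.
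\end{proof}

\begin{remark}\label{sharp}
Both ingredients in the definition of a split algebra are needed.

Without the retraction there are moduli. The subalgebras of $\CC[x,y]$ generated by three general quartic forms are the coordinate rings of rational plane quartics. They have the same Hilbert series, and their isomorphism classes vary continuously.

It is also essential that the grading comes from a polynomial ring. For a solution of $a^2+b^2+c^2=3abc$ in positive integers, the weighted projective plane $\PP(a^2,b^2,c^2)$ has the same anticanonical Hilbert function as $\PP^2$, see \cite{HP10, AK16}. The anticanonical rings of these planes are normal toric rings, hence rings of invariants of tori if one forgets the grading. Nevertheless they represent infinitely many isomorphism classes of graded algebras.
\end{remark}

\section{Outlook}\label{secout}

We have seen that the order of a ring of invariants bounds the degrees of its generators and, together with the dimension, determines the ring up to finitely many possibilities. We close with three directions in which the analogy with the order of a finite group might go further.

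\subsection{The exact form of Noether's bound}

Cyclic groups acting on a line have $\beta(R)=N(R)$, so the best possible bound in terms of the order lies between $N(R)$ and the bound $N(R)^2$ of Theorem \ref{noether}. The smaller value is correct for the null cone by Theorem \ref{sigma}, and for generators in the equidimensional case by Remark \ref{equidim}.

\begin{ques}
Does $\beta(R)\leq N(R)$ hold for every ring of invariants of a reductive group, or even for every split algebra?
\end{ques}

\subsection{Connected groups}

For $\CC^*$ acting with $n$ weights equal to $1$ and $n$ weights equal to $-1$, the order is $2^{2n-1}/\binom{2n-2}{n-1}$. It tends to infinity with $n$, although the general fibre always has degree $2$. This suggests that cyclicity is not essential in Corollary \ref{cyclic}.

\begin{ques}
Let $G$ be connected and $V^G=0$. Is the dimension of $\CC[V]^G$ bounded in terms of its order?
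\end{ques}

\subsection{Forgetting the grading}

The proof of Theorem \ref{finitegen} uses that the generators have bounded degrees as polynomials on $V$. It gives no information if one only knows that the rings belong to a bounded family as abstract algebras.

\begin{ques}
Consider a family of singularities over a base of finite type. Do the members which are quotients of a smooth point by a reductive group fall into finitely many analytic isomorphism classes?
\end{ques}

\begin{thebibliography}{AHN17}

\bibitem[AK16]{AK16} M.~Akhtar and A.~Kasprzyk, \emph{Mutations of fake weighted projective planes}, Proc. Edinb. Math. Soc. (2) \textbf{59} (2016), 271--285.

\bibitem[AB05]{AB05} V.~Alexeev and M.~Brion, \emph{Moduli of affine schemes with reductive group action}, J. Algebraic Geom. \textbf{14} (2005), 83--117.

\bibitem[AHN17]{AHN17} J.~\`Alvarez Montaner, C.~Huneke and L.~N\'u\~nez-Betancourt, \emph{$D$--modules, Bernstein--Sato polynomials and $F$--invariants of direct summands}, Adv. Math. \textbf{321} (2017), 298--325.

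\bibitem[AYY13]{AYY13} J.~An, J.-K.~Yu and J.~Yu, \emph{On the dimension datum of a subgroup and its application to isospectral manifolds}, J. Differential Geom. \textbf{94} (2013), 59--85.

\bibitem[AH20]{AH20} T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem[Bou87]{Bou87} J.-F.~Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

\bibitem[BH98]{BH98} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem[Der01]{Der01} H.~Derksen, \emph{Polynomial bounds for rings of invariants}, Proc. Amer. Math. Soc. \textbf{129} (2001), 955--963.

\bibitem[Der04]{Der04} H.~Derksen, \emph{Degree bounds for syzygies of invariants}, Adv. Math. \textbf{185} (2004), 207--214.

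\bibitem[EH87]{EH87} D.~Eisenbud and J.~Harris, \emph{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. \textbf{46} (1987), 3--13.

\bibitem[ESS19]{ESS19} D.~Erman, S.~V~Sam and A.~Snowden, \emph{Big polynomial rings and Stillman's conjecture}, Invent. Math. \textbf{218} (2019), 413--439.

\bibitem[HP10]{HP10} P.~Hacking and Yu.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. \textbf{146} (2010), 169--192.

\bibitem[Hei83]{Hei83} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem[HR74]{HR74} M.~Hochster and J.~L.~Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974), 115--175.

\bibitem[HU85]{HU85} C.~Huneke and B.~Ulrich, \emph{Divisor class groups and deformations}, Amer. J. Math. \textbf{107} (1985), 1265--1303.

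\bibitem[Kem79]{Kem79} G.~Kempf, \emph{The Hochster--Roberts theorem of invariant theory}, Michigan Math. J. \textbf{26} (1979), 19--32.

\bibitem[Kno89]{Kno89} F.~Knop, \emph{Der kanonische Modul eines Invariantenrings}, J. Algebra \textbf{127} (1989), 40--54.

\bibitem[Nam16]{Nam16} Y.~Namikawa, \emph{A finiteness theorem on symplectic singularities}, Compos. Math. \textbf{152} (2016), 1225--1236.

\bibitem[Noe16]{Noe16} E.~Noether, \emph{Der Endlichkeitssatz der Invarianten endlicher Gruppen}, Math. Ann. \textbf{77} (1916), 89--92.

\bibitem[Pop81]{Pop81} V.~L.~Popov, \emph{Constructive invariant theory}, Ast\'erisque \textbf{87--88} (1981), 303--334.

\bibitem[Pop92]{Pop92} V.~L.~Popov, \emph{Groups, generators, syzygies, and orbits in invariant theory}, Translations of Mathematical Monographs \textbf{100}, American Mathematical Society, 1992.

\bibitem[Smi97]{Smi97} K.~E.~Smith, \emph{Tight closure in graded rings}, J. Math. Kyoto Univ. \textbf{37} (1997), 35--53.

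\bibitem[Sta79]{Sta79} R.~P.~Stanley, \emph{Invariants of finite groups and their applications to combinatorics}, Bull. Amer. Math. Soc. (N.S.) \textbf{1} (1979), 475--511.

\bibitem[Wey39]{Wey39} H.~Weyl, \emph{The classical groups. Their invariants and representations}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
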